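\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb H}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}

\title{Finite simple isometry groups and normalizers of hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every finite-volume hyperbolic 3-orbifold is the quotient of a hyperbolic manifold by its full isometry group, and that this group can be taken to be any finite simple group of sufficiently large rank. The same holds in every dimension for lattices that are virtually compact special or arithmetic of the simplest type. We deduce that every finite group is the isometry group of a finite cover of any such orbifold. The method also shows that non-elementary virtually compact special hyperbolic groups without finite normal subgroups are fully residually alternating.
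\end{abstract}
\maketitle

\section{Introduction}

Let $G=\Isom(\HH^n)$, $n\ge2$. The isometry group of a finite-volume hyperbolic manifold $\HH^n/\Theta$ is $N_G(\Theta)/\Theta$, and for $n\geq3$ Mostow--Prasad rigidity identifies $N_G(\Theta)$ with $\Aut(\Theta)$. One can try to prescribe either the lattice $N_G(\Theta)$ or the finite group $N_G(\Theta)/\Theta$.

For the first problem, Agol, Cheetham-West and Minsky \cite{ACM} proved that a torsion-free non-arithmetic lattice in $\PSL(2,\mathbb C)$ is the normalizer of a sublattice of any given finite-index subgroup. They also treated virtually special non-arithmetic lattices in higher dimensions. Belolipetsky and Cheetham-West \cite{BC} extended this to torsion-free arithmetic lattices in dimension 3 and to those of the simplest type in all dimensions. These theorems do not specify the finite quotient. For the second problem, every finite group is the isometry group of some hyperbolic $n$-manifold, by Greenberg \cite{Gr} for $n=2$, Kojima \cite{Ko} for $n=3$, and Belolipetsky--Lubotzky \cite{BL} in general. Arithmetic examples are given in \cite{BC}. These theorems do not specify the normalizer.

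In this paper we prescribe both at once. By the \emph{rank} of a finite simple group we mean its Lie rank, or $m$ in the case of $\Alt(m)$.

\begin{defn}
A lattice $\Gamma<G$ is \textbf{admissible} if it is virtually compact special or arithmetic of the simplest type.
\end{defn}

Torsion, cusps and orientation-reversing elements are allowed. Every lattice is admissible when $n=2$, and also when $n=3$ by the theorems of Agol \cite{Ag} and Wise \cite{Wi}.

\begin{theorem}\label{main}
Let $\Gamma<G$ be an admissible lattice. For every finite simple group $S$ of sufficiently large rank there is a torsion-free normal subgroup $\Theta\triangleleft\Gamma$ with
\[
\Gamma/\Theta\cong S\qquad\text{and}\qquad N_G(\Theta)=\Gamma .
\]
Moreover, $N_G(\Theta\cap\Delta)=\Gamma$ for every finite-index normal subgroup $\Delta\triangleleft\Gamma$ such that $S$ is not a composition factor of $\Gamma/\Delta$.
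\end{theorem}

Thus $M=\HH^n/\Theta$ has $\Isom(M)\cong S$ and $M/\Isom(M)=\HH^n/\Gamma$. The last sentence of the theorem contains the normalizer theorems of \cite{ACM,BC}. The bound on the rank must depend on $\Gamma$, and it cannot be replaced by a bound on the order (Section~\ref{remarks}).

For $n=2$, the existence of the alternating quotients is Higman's conjecture, proved by Everitt \cite{Ev}; see also \cite{LS1}. Classical quotients are known for many Fuchsian groups \cite{LTW,LS2}. We know of no earlier proof that every hyperbolic 3-manifold group maps onto all large alternating groups.

We give two further results. The first lets one choose the orbifold that is covered in the theorems of \cite{Gr,Ko,BL,BC}.

\begin{theorem}\label{covers}
Let $\Gamma<G$ be admissible and let $T$ be a finite group. Then $\HH^n/\Gamma$ has infinitely many finite manifold covers with full isometry group isomorphic to $T$.
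\end{theorem}

The second gives a positive answer to Problem 5.19(i) in Caprace's survey \cite{Cap}.

\begin{theorem}\label{hyp}
Let $\Gamma$ be a non-elementary, virtually compact special hyperbolic group with no non-trivial finite normal subgroup, and let $\Phi\subset\Gamma$ be finite. Every finite simple group of sufficiently large rank is the image of $\Gamma$ under a homomorphism that is injective on $\Phi$.
\end{theorem}

The proof has two parts. We first construct a regular cover of $\HH^n/\Gamma$ that has crystallographic deck group and carries a non-trivial cocycle of finite support. We then bend permutation representations of the deck group along translates of this cocycle. The bent homomorphisms are onto, and they distinguish elements of $\Gamma$ by the size of their supports in $S$. This rules out extra symmetries.

Several ingredients have earlier sources. Using a geodesic without symmetries to control a normalizer is the idea of \cite{ACM}, and the reduction to finitely many overlattices is used in \cite{BC}. Lemma~\ref{class} is related to the wall projection and omnipotence results of \cite{HW,Wi,Sh}. The passage from a finitely supported cocycle to free quotients is as in Howie's largeness criterion \cite{Ho}. Our deformation is a version of bending \cite{JM}, and it plays the role of the handles in the coset diagrams of \cite{Ev,LTW}.

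\section{Walls and separability}

Fix a lattice $\Gamma<G$. The following lemma goes back to Wang \cite{Wa}; see also \cite[Proposition 3.1]{BC}.

\begin{lemma}
Only finitely many lattices contain $\Gamma$.
\end{lemma}
\begin{proof}
Covolumes in $G$ are bounded below, so $\Gamma$ has bounded index in any such lattice. That lattice therefore normalizes one of finitely many finite-index subgroups of $\Gamma$. Each of these has finite index in its normalizer.
\end{proof}

We write $\Sigma$ for the union of the lattices containing $\Gamma$.

Fix $o\in\HH^n$. For $H\le\Gamma$ let $C_H$ be the convex hull of $Ho$. If $H$ is geometrically finite, then it is finitely generated and bounded neighborhoods of $C_H$ have finite volume modulo $H$ (see \cite{Bow,Hr}). Hence, for every $r$,
\begin{equation}\label{gf}
\{\gamma\in\Gamma: d(\gamma o,C_H)\le r\}\ \text{ is a finite union of cosets } H\gamma .
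\end{equation}

\begin{lemma}\label{overlap}
Given a geometrically finite $H\le\Gamma$ and $r>0$, there is $D$ with the following property. If $a,g\in\Gamma$ and $d(a^ko,gC_H)\le r$ for $D$ distinct integers $k$, then $a^j\in gHg^{-1}$ for some $j\neq0$.
\end{lemma}
\begin{proof}
By \eqref{gf}, two of the elements $g^{-1}a^k$ lie in the same coset of $H$.
\end{proof}

Let $X$ be the universal cover of a finite presentation complex of $\Gamma$. Its vertex set is $\Gamma$, and $\Gamma$ acts freely on the left. For $A\subset\Gamma$, let $\partial A$ be the set of edges with exactly one endpoint in $A$. It is the support of the coboundary $\delta1_A$.

\begin{defn}
A \textbf{wall} is a pair $(A,H)$, where $H\le\Gamma$ is geometrically finite, $A\subset\Gamma$ is $H$-invariant, and $\partial A$ consists of finitely many $H$-orbits. It \textbf{cuts} a loxodromic element $a$ if $a^k\in A$ and $a^{-k}\notin A$ for all large $k$.
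\end{defn}

If $(A,H)$ cuts $a$, then $\langle a\rangle\cap H=1$. We may always replace $H$ by a subgroup of finite index. Admissibility will be used only through the next lemma.

\begin{lemma}\label{adm}
Let $\Gamma$ be admissible.
\begin{enumerate}
\item Every product $g_0H_1g_1\cdots H_tg_t$, with $g_i\in\Gamma$ and $H_i\le\Gamma$ geometrically finite, is closed in the profinite topology.
\item Every loxodromic element of $\Gamma$ is cut by a wall.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The group $\Gamma$ is hyperbolic relative to its virtually abelian cusp groups. Its relatively quasiconvex subgroups are the geometrically finite ones, and they include the undistorted subgroups \cite{Hr}. They are separable: this is \cite{BHW} for lattices of the simplest type, and it follows from \cite[Theorem 1.3]{CDW}, applied to a finite-index subgroup, for virtually compact special lattices. Minasyan and Mineh \cite[Theorem 1.8]{MM} prove that if the finitely generated relatively quasiconvex subgroups of a finitely generated group, hyperbolic relative to virtually abelian subgroups, are separable, then so are their finite products. This gives (1).

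(2) Suppose that a finite-index subgroup $\Gamma_0$ acts freely and cocompactly on a CAT(0) cube complex. Choose a $\Gamma_0$-equivariant map from $\Gamma$ to its vertices. A power of $a$ has an axis, which crosses some hyperplane transversally. Let $A$ be the preimage of the appropriate halfspace and let $H$ be the stabilizer of that halfspace in $\Gamma_0$. Then $H$ acts cocompactly on the hyperplane, so it is undistorted and $\partial A$ is $H$-finite. The two ends of the axis diverge from the hyperplane on opposite sides, so $(A,H)$ cuts $a$.

If $\Gamma$ is of the simplest type and $n\ge3$, the axis of $a$ crosses a rational hyperplane of $\HH^n$ transversally, since these are dense. The stabilizer $H$ of the appropriate halfspace acts on the hyperplane with finite covolume. Let $A$ be the set of $\gamma$ with $\gamma o$ in that halfspace. Then $\partial A$ is $H$-finite by \eqref{gf}.
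\end{proof}

Let $(A,H)$ cut $a$. Join $1$ to $a$ by an edge path, and let $P_a$ be the bi-infinite concatenation of its $\langle a\rangle$-translates. Since $\langle a\rangle\cap H=1$, this path meets $\partial A$ only finitely often, and the sum of $\delta1_A$ along it is $1$. If $K\triangleleft\Gamma$ and $[H:H\cap K]<\infty$, put
\[
c_K=\sum_{g\in K/(H\cap K)} g\,\delta1_A .
\]
This locally finite sum is a $K$-invariant cocycle. It is supported in $K\partial A$, which consists of finitely many $K$-orbits.

\begin{lemma}\label{dual}
If $\Gamma$ is admissible, there is a finite-index subgroup $\Delta_a\triangleleft\Gamma$ with the following property. If $K$ as above lies in $\Delta_a$, then the terms of $c_K$ whose supports meet $P_a$ are the cochains $a^k\delta1_A$ with $a^k\in KH$, each occurring once. In particular, if $j>0$ and $a^j\in K$, then $c_K$ is positive on the part of $P_a$ from $1$ to $a^j$.
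\end{lemma}
\begin{proof}
The elements $g$ for which $g\partial A$ meets $P_a$ form finitely many double cosets $\langle a\rangle gH$. By Lemma~\ref{adm}(1), we can choose $\Delta_a$ disjoint from all of them except $\langle a\rangle H$. For $a^k\in KH$, the set $K\cap a^kH$ is a single coset of $H\cap K$. This proves the first assertion. These exponents $k$ form a subgroup $k_0\Z$ containing $j$, and the value of $c_K$ on the stated path is $j/k_0$.
\end{proof}

\section{Geodesics without symmetries}

The simply transitive geodesics of \cite[Lemma 3.2]{ACM} are found by counting. We need a version that treats all overlattices at once and avoids given subgroups, and we construct it directly.

\begin{lemma}\label{axis}
Let $\Delta\triangleleft\Gamma$ have finite index, and let $H_1,\dots,H_t\le\Gamma$ be geometrically finite of infinite index. There is a loxodromic $w\in\Delta$ such that
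\begin{enumerate}
\item every element of $\Sigma$ that preserves the axis of $w$ lies in $\Delta$;
\item no non-trivial power of $w$ is conjugate in $\Gamma$ into any $H_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a unit tangent vector \emph{bad} if its base point is fixed by a non-trivial element of $\Sigma$, or if it is tangent to a geodesic with both ends in a $\Gamma$-translate of the limit set of some $H_i$. These limit sets are nowhere dense, and the translates of $C_{H_i}$ are locally finite by \eqref{gf}. So the bad vectors form a closed, nowhere dense, $\Gamma$-invariant set.

Axes of elements of $\Delta$ are dense in the unit tangent bundle, while the orbit of an axis under a lattice $\Lambda\geq\Gamma$ is locally finite. We can therefore choose $a_1,a_2,a_3\in\Delta$ whose axes $\alpha_1,\alpha_2,\alpha_3$ lie in distinct $\Lambda$-orbits for every such $\Lambda$, with $\alpha_1$ tangent to a vector that is not bad.

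Put $w=a_1^sa_2^sa_3^s$ and
\[
\beta_1=\alpha_1,\quad \beta_2=a_1^s\alpha_2,\quad \beta_3=a_1^sa_2^s\alpha_3,\quad \beta_{k+3}=w\beta_k .
\]
Fix a small $\epsilon>0$. The $\alpha_i$ have no common endpoints, so the usual local-to-global estimate applies. For large $s$ the element $w$ is loxodromic, and its axis $\beta$ contains consecutive segments $I_k$, $k\in\Z$, with $I_k$ within $\epsilon$ of $\beta_k$. Their lengths tend to infinity with $s$, and the gaps between them stay bounded. In particular, $\beta$ is tangent to a vector that is not bad. This gives (2), and shows that no non-trivial element of $\Sigma$ fixes $\beta$ pointwise.

By discreteness there is $D$, independent of $s$, such that for each $\Lambda$ no segment of length $D$ lies within distance $1$ of two distinct lines in $\Lambda\{\alpha_1,\alpha_2,\alpha_3\}$. Take $s$ large compared with $D$. Then $\beta$ is none of the $\beta_k$, and consequently the $\beta_k$ are distinct.

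Suppose that $\lambda\in\Lambda$ preserves $\beta$. Each $\lambda I_k$ overlaps some $I_{k'}$ in length at least $D$, so $\lambda\beta_k=\beta_{k'}$. The map $k\mapsto k'$ is a monotone bijection of $\Z$. It preserves residues modulo $3$, so it is a translation by a multiple of $3$. After multiplying $\lambda$ by a power of $w$, we may assume that it preserves $\alpha_1$ and the oriented line $\beta$. It then fixes the point of $\beta$ closest to $\alpha_1$. Hence it fixes $\beta$ pointwise and is trivial.
\end{proof}

\section{Crystallographic quotients}

In this section $\Gamma$ is admissible.

\begin{lemma}\label{class}
Let $\Delta\triangleleft\Gamma$ have finite index, let $w\in\Delta$ be loxodromic, and let $Q_1,\dots,Q_t\le\Delta$ be geometrically finite. Suppose that no non-trivial power of $w$ is conjugate in $\Delta$ into any $Q_i$. Then there are a finite-index subgroup $\Delta''\triangleleft\Gamma$ contained in $\Delta$ and a homomorphism $\psi:\Delta''\to\Z$ that is non-zero on $\langle w\rangle\cap\Delta''$ and vanishes on $gQ_ig^{-1}\cap\Delta''$ for all $i$ and all $g\in\Delta$.
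\end{lemma}
\begin{proof}
Add $Q_0=1$ to the list. Choose connected $Q_i$-invariant subgraphs $Z_i\subset X$ with $Z_i/Q_i$ finite. Take $Z_0$ so large that every edge and the boundary of every 2-cell lies in a $\Delta$-translate of $Z_0$. Let $(A,H)$ cut $w$, with $H\le\Delta$.

We claim that for large $s$ no $gZ_i$, $g\in\Delta$, contains both an edge of $\partial A$ and an edge of $w^s\partial A$. By Lemma~\ref{overlap}, neither endpoint of the axis of $w$ is a limit point of $H$. So $C_H$ has bounded projection to this axis. If $gZ_i$ contains two such edges, then $gC_{Q_i}$ comes within bounded distance of both $C_H$ and $w^sC_H$. By thin triangles and convexity, it passes within distance $r$ of each of $o,wo,\dots,w^so$, where $r$ is independent of $s$ and $g$. For large $s$ this contradicts Lemma~\ref{overlap}.

Fix such an $s$, so large that all crossings of $P_w$ with $\partial A$ occur within $s$ consecutive periods of $P_w$. Let $B_i$ be the set of $g\in\Delta$ such that $gZ_i$ contains an edge of $\partial A$. It is a finite union of double cosets $HbQ_i$. The claim says that $w^s\notin B_iB_i^{-1}$, and this set is closed by Lemma~\ref{adm}(1). Let $\Delta_w$ be given by Lemma~\ref{dual}. We can choose a finite-index subgroup $\Delta'\triangleleft\Gamma$ contained in $\Delta\cap\Delta_w$ with
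\[
w^s\Delta'\cap B_iB_i^{-1}=\emptyset\ \text{ for all }i,\qquad w^k\notin\Delta'H\ \text{ for }0<k<2s.
\]
Put $\theta_1=c_{\Delta'}$ and $\theta_2=w^s\theta_1$. By the first condition, no $gZ_i$ with $g\in\Delta$ contains edges from the supports of both cocycles.

Label each oriented edge $y$ of $X$ by
\[
x_1^{\theta_1(y)}x_2^{\theta_2(y)}\in D_\infty=\langle x_1,x_2\mid x_1^2,x_2^2\rangle .
\]
The boundary of a 2-cell meets at most one of the two supports, so its label is trivial. Reading labels along paths from $1$ therefore defines a homomorphism $\phi:\Delta'\to D_\infty$.

The group $gQ_ig^{-1}\cap\Delta'$ preserves the connected graph $gZ_i$. Its image thus lies in a conjugate of $\langle x_1\rangle$ or $\langle x_2\rangle$. On the other hand, by Lemma~\ref{dual} and the second condition, $P_w$ meets the two supports in alternating blocks, each of total weight $1$. So $\phi(\langle w\rangle\cap\Delta')$ is infinite. Let $\Delta''$ be the normal core in $\Gamma$ of $\phi^{-1}\langle x_1x_2\rangle$, and let $\psi$ be the restriction of $\phi$.
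\end{proof}

A \emph{crystallographic group} is a discrete cocompact group $E$ of isometries of some $\mathbb R^d$. We denote its translation subgroup by $L$. A finitely generated virtually abelian group is crystallographic if it has no non-trivial finite normal subgroup.

\begin{prop}\label{cryst}
Let $\Delta_0\triangleleft\Gamma$ have finite index. There are a surjection $\pi:\Gamma\to E$ onto a crystallographic group of dimension at least $2$, with kernel $K\le\Delta_0$, and an element $v\in\Gamma\setminus K$, such that
\begin{enumerate}
\item $K\backslash X$ carries a finitely supported integral 1-cocycle that is non-zero on some loop;
\item $\lambda v\lambda^{-1}\in K$ for every $\lambda\in\Sigma\setminus\Gamma$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose a loxodromic $a$ and a wall $(A,H)$ cutting it. Choose a finite-index subgroup $\Delta\triangleleft\Gamma$ contained in $\Delta_0\cap\Delta_a$, of index at least $3$. Let $w$ be given by Lemma~\ref{axis} for the subgroups $H$ and $\langle a\rangle$. Consider the subgroups
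\[
gHg^{-1}\cap\Delta,\quad g\langle a\rangle g^{-1}\cap\Delta\quad(g\in\Gamma),\qquad
\lambda\langle w\rangle\lambda^{-1}\cap\Delta\quad(\lambda\in\Sigma\setminus\Delta).
\]
They fall into finitely many $\Delta$-conjugacy classes. By Lemma~\ref{axis}, none of them contains a non-trivial power of $w$. Lemma~\ref{class} gives $\psi:\Delta''\to\Z$ vanishing on their intersections with $\Delta''$.

Choose a non-trivial power $v$ of $w$ all of whose $\Sigma$-conjugates lie in $\Delta''$. Then
\begin{equation}\label{psi}
\psi(v)\ne0,\qquad \psi(\lambda v\lambda^{-1})=0\quad\text{for }\lambda\in\Sigma\setminus\Delta .
\end{equation}
Let $K_0$ be the normal core of $\ker\psi$ in $\Gamma$. Then $L_0=\Delta''/K_0$ is a free abelian normal subgroup of finite index in $\Gamma/K_0$. Let $E$ be the quotient of $\Gamma/K_0$ by its maximal finite normal subgroup. It is crystallographic, and $L_0$ embeds in $L$. In particular, $v\notin K$.

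If $\pi(g)\in L$, then $g$ centralizes $L_0$. Hence $\psi(gvg^{-1})=\psi(v)$, and $g\in\Delta$ by \eqref{psi}. So $K\le\Delta$ and $|E/L|\ge3$. The latter forces the dimension to be at least $2$.

Both $H\cap\Delta''$ and $\langle a\rangle\cap\Delta''$ lie in $K_0$. By Lemma~\ref{dual}, the cocycle $c_K$ descends to a cocycle as in (1). Finally, if $\lambda\in\Sigma\setminus\Gamma$, then $g\lambda\in\Sigma\setminus\Delta$ for all $g\in\Gamma$. So $\lambda v\lambda^{-1}\in K_0$ by \eqref{psi}.
\end{proof}

\section{Simple quotients}\label{simple}

In this section $\Gamma$ is any finitely presented group. We assume given a surjection $\pi:\Gamma\to E$ onto a crystallographic group of dimension $d\ge2$, with kernel $K$. We also assume that $Y=K\backslash X$ carries a finitely supported integral cocycle $c$ and a loop $\xi$ with $c(\xi)\ne0$. The group $E$ acts freely and cocompactly on $Y$, so $Y$ has one end.

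A \emph{connection} on $Y$ labels oriented edges by elements of a group, with opposite edges receiving inverse labels, so that the product around each 2-cell is trivial. The product $\kappa(p)$ along a path $p$ then depends only on its homotopy class relative to its endpoints. For $\gamma\in\Gamma$, let $p_\gamma$ be the image in $Y$ of an edge path from $1$ to $\gamma$. For the generators of the presentation we take single edges.

\begin{lemma}\label{conn}
There is a finitely supported connection $\kappa$ on $Y$, with values in a non-abelian free group $F$ of finite rank, such that the functions
\[
f_k:E\to F,\qquad f_k(e)=\kappa(e^{-1}p_k)\qquad(k\in K)
\]
have the following properties.
\begin{enumerate}
\item The homomorphism $k\mapsto f_k(1)$ maps $K$ onto $F$.
\item Some $f_k$ has support exactly $\{1\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a vector $u\in L$ fixed by no non-trivial element of the point group $E/L$. Let $t\in E$ be translation by $su$, where $s$ is large. For $i\in\{0,1,3\}$, the supports of the cocycles $t^ic$ are then far apart, and $t^i\xi$ meets only the support of $t^ic$. Hence
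\[
\kappa_0(y)=x_0^{c(y)}\,x_1^{(tc)(y)}\,x_3^{(t^3c)(y)}
\]
is a connection with values in the free group on $x_0,x_1,x_3$, and $\kappa_0(t^i\xi)=x_i^{c(\xi)}$.

Delete the support of $\kappa_0$ from the 1-skeleton of $Y$. All but finitely many vertices lie in one component $Y_\infty$. Choose paths $q_x$ from a base vertex in $Y_\infty$ to each vertex $x$, staying in $Y_\infty$ when $x\in Y_\infty$. For an edge $y$ from $x$ to $x'$ put $\kappa(y)=\kappa_0(q_xyq_{x'}^{-1})$. This is again a finitely supported connection, and it is trivial on the same loops as $\kappa_0$. Let $F$ be the group generated by its values. The loops at any vertex realize all of $F$, which proves (1). Also $F$ is non-abelian, since it contains conjugates of non-trivial powers of $x_0$ and $x_1$.

Call a subset of $E$ a \emph{support} if it is the support of some $f_k$. Supports are finite. Conjugating $k$ by $\gamma\in\Gamma$ translates its support by $\pi(\gamma)$. Suppose that $f_k(1)$ and $f_{k'}(1)$ are non-trivial. By (1), after conjugating $k'$ in $K$ we may assume that they do not commute. The support of $f_{[k,k']}$ then contains $1$ and lies in the intersection of the two supports.

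There is therefore a smallest support $J$ containing $1$. For $j\in J$ we have $J\subset j^{-1}J$, so $J$ is a finite subgroup. We show that it is trivial.

Let $j\in J$. For each $i$, the loop $t^i\xi$ is freely homotopic to some $p_k$, and the support of $f_k$ contains $1$. It thus contains $j$, so $j^{-1}t^i\xi$ meets the support of some $t^{i'}c$. This places $t^{-i'}j^{-1}t^i$ in a finite set depending only on $c$ and $\xi$. Consequently the isometry $j^{-1}$ of $\mathbb R^d$ sends each of the points $0,su,3su$ to within distance $C$ of one of these points, where $C$ is independent of $s$.

The three mutual distances are distinct. So for large $s$, each of the three points is moved by at most $C$. The linear part of $j^{-1}$ then moves $u$ by at most $2C/s$. For large $s$ it fixes $u$, and hence is trivial. Thus $j$ is a translation of finite order, and $j=1$.
\end{proof}

We will use Weigel's theorem on residual properties of free groups, in the form proved in \cite{DPSS}: a non-abelian free group is residually in any infinite collection of pairwise non-isomorphic non-abelian finite simple groups. Equivalently, given $1\ne x\in F$, all but finitely many such simple groups are quotients of $F$ in which $x$ survives.

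\begin{lemma}\label{bend}
For every finite $\Phi\subset\Gamma$ there are a finite set $R\subset E$ containing $1$ and a constant $b$ with the following property. Let $\sigma:E\to\mathcal G$ be a homomorphism to a group, and let $B\le\mathcal G$ be finite and quasisimple with $|B/Z(B)|\ge b$. Suppose that the groups $B_e=\sigma(e)B\sigma(e)^{-1}$ commute with each other for distinct $e\in R$. Then there is a surjection $\rho:\Gamma\to\langle\sigma(E),B\rangle$ with
\[
\rho(\gamma)\in\Big(\prod_{e\in R}B_e\Big)\sigma(\pi\gamma)\qquad\text{for all }\gamma\in\Phi .
\]
\end{lemma}
\begin{proof}
Take $\kappa$ as in Lemma~\ref{conn}. Choose $k_0\in K$ such that $f_{k_0}$ has support $\{1\}$, and choose $k_1,\dots,k_r\in K$ such that the $f_{k_i}(1)$ generate $F$.

For a path $p$, let $R(p)$ be the finite set of $e$ for which $e^{-1}p$ meets the support of $\kappa$. Let $R_1$ be the union of the $R(p_\gamma)$ over the generators $\gamma$ of the presentation. Enlarge $\Phi$ to contain these generators, all the $k_i$, and a preimage $\gamma_e$ of each $e\in R_1$. Let $R$ contain $1$ and all $R(p)$, where $p$ is either $p_\gamma$ with $\gamma\in\Phi$ or the boundary of one of a set of representatives for the $E$-orbits of 2-cells.

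For large $b$, Weigel's theorem gives a surjection $F\to B/Z(B)$ in which $f_{k_0}(1)$ survives. Lift it to $\eta:F\to B$. The lift is onto because $B$ is perfect. For an edge $y$ put
\[
\widetilde\kappa(y)=\prod_{e\in E}\sigma(e)\,\eta\big(\kappa(e^{-1}y)\big)\,\sigma(e)^{-1}.
\]
The non-trivial factors are indexed by a subset of a left translate of $R$, so they commute. We have $\widetilde\kappa(ey)=\sigma(e)\widetilde\kappa(y)\sigma(e)^{-1}$. If $R(p)\subset R$, collecting commuting factors gives
\begin{equation}\label{collect}
\widetilde\kappa(p)=\prod_{e\in R(p)}\sigma(e)\,\eta\big(\kappa(e^{-1}p)\big)\,\sigma(e)^{-1}.
\end{equation}
In particular, $\widetilde\kappa$ is a connection. Since $p_{\gamma\gamma'}$ is homotopic to $p_\gamma$ followed by $\pi(\gamma)p_{\gamma'}$, the formula
\[
\rho(\gamma)=\widetilde\kappa(p_\gamma)\,\sigma(\pi\gamma)
\]
defines a homomorphism into $\langle\sigma(E),B\rangle$. By \eqref{collect} it has the required form on $\Phi$.

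It remains to prove surjectivity. By \eqref{collect}, $\rho(k_0)$ is a non-central element of $B$. Also $\rho(k_i)$ normalizes $B$ and acts on it as conjugation by $\eta(f_{k_i}(1))$. So $\rho(\Gamma)$ contains the normal closure of $\rho(k_0)$ in $B$, which is $B$.

For $e\in R_1$, the product $\prod_{e'\in R}B_{e'}$ normalizes $B_e$. Hence $\rho(\gamma_e)B\rho(\gamma_e)^{-1}=B_e$, and $B_e\le\rho(\Gamma)$. For each generator $\gamma$ it follows that $\widetilde\kappa(p_\gamma)$, and therefore $\sigma(\pi\gamma)$, lies in $\rho(\Gamma)$.
\end{proof}

The next lemma supplies permutation representations of coprime degrees. This will let us reach every large dimension.

\begin{lemma}\label{sets}
Let $R\subset E$ be finite with $1\in R$. There are $E$-sets $\Omega_1,\Omega_2$ of sizes $z$ and $z+1$, with $z\ge5$ odd, on each of which $E$ acts by even permutations, and a subset $I\subset\Omega=\Omega_1\sqcup\Omega_2$, such that
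\begin{enumerate}
\item each $e\in R\setminus\{1\}$ fixes at most a tenth of each $\Omega_i$;
\item the sets $eI$, $e\in R$, are pairwise disjoint and together cover at most a tenth of each $\Omega_i$;
\item the $E$-translates of $I$ are the edges of a connected hypergraph on $\Omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $R^*=R^{-1}R$ and fix a large $\ell_0$. Call a finite $E$-set \emph{good} if for each orbit $O$ there is a prime $\ell\ge\ell_0$ such that every point of $O$ has stabilizer $\ell L$ in $L$.

Given a prime $p$, choose a prime $\ell\ge\ell_0$ different from $p$. Let $W$ be the set of cosets of a Sylow $p$-subgroup of $E/\ell L$. The group $L/\ell L$ acts freely on $W$, so $W\times W$ is good. Its size is prime to $p$, and $E$ acts on it by even permutations. As $p$ varies, these sizes have greatest common divisor $1$. Disjoint unions therefore give good $E$-sets of every large size on which $E$ acts by even permutations. Choose $\Omega_1,\Omega_2$ among them.

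Let $O$ be an orbit and let $1\ne e\in R^*$. Since $\ell$ is large, either $e\in L\setminus\ell L$, or $e$ acts non-trivially on $L/\ell L$. In the first case $e$ has no fixed point in $O$. In the second, its fixed points in any $L$-orbit lie in a proper affine subspace. So $e$ fixes at most $|O|/\ell$ points, which gives (1).

Call a point \emph{free} if no non-trivial element of $R^*$ fixes it. For large $\ell_0$, at least nine tenths of $O$ is free, and $|R^*|(1+\log_2|O|)\le|O|/10$. We build a subset $I_O\subset O$, starting from one free point. The components of the hypergraph formed by the translates of $I_O$ are blocks of imprimitivity. If the block containing $I_O$ is not $O$, it has at most $|O|/2$ points. In that case add to $I_O$ a free point outside this block and outside $R^*I_O$.

Each step at least doubles the block, so $|I_O|\le1+\log_2|O|$ throughout and the required point always exists. The process stops when the hypergraph on $O$ is connected. The union $I$ of the sets $I_O$ satisfies (2) and (3).
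\end{proof}

We now fix notation for the simple groups; see \cite[Chapter 2]{KL}. A \emph{space} $V$ is a finite set, or a finite vector space carrying either no form or a non-degenerate symplectic, Hermitian or quadratic form. Quadratic forms are required to have non-degenerate polar form. For sets, dimension means cardinality. The symbol $\perp$ means disjoint union, direct sum or orthogonal sum, as appropriate.

Let $\Cl(V)$ be the commutator subgroup of the automorphism group of $V$. It is quasisimple when $m=\dim V\ge10$. Every finite simple group of large rank is $S=\Cl(V)/Z(\Cl(V))$ for some $V$ of large dimension.

For $g\in\Cl(V)$, let $\nu(g)$ be the number of points moved by $g$ if $V$ is a set. Otherwise let it be the codimension of a largest eigenspace of $g$ over the algebraic closure. Then $\nu(g^{-1})=\nu(g)$ and $\nu(gh)\le\nu(g)+\nu(h)$, and $\nu$ descends to $S$. For $m\ge10$, automorphisms of $S$ are induced by permutations or semilinear similarities of $V$, together with inverse transpose in the linear case. Hence \emph{$\nu$ is invariant under $\Aut(S)$}.

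We also use the following standard fact. If $V=U_1\perp U_2\perp U_3$ and $\dim U_2\ge10$, then
\begin{equation}\label{gen}
\Cl(V)=\langle\Cl(U_1\perp U_2),\ \Cl(U_2\perp U_3)\rangle .
\end{equation}
For sets, use the 3-cycles through two given points of $U_2$. In the linear case, use the elementary matrices in the row and column of a basis vector of $U_2$. In the other cases, choose a hyperbolic pair $u,u'\in U_2$. The unipotent radicals of the stabilizers of the lines $\langle u\rangle$ and $\langle u'\rangle$ generate $\Cl(V)$. Modulo a subgroup of $\Cl(U_2)$, each radical is the additive group of $\langle u,u'\rangle^\perp$. This space is the sum of its intersections with $U_1\perp U_2$ and $U_2\perp U_3$, which proves \eqref{gen}.

\begin{theorem}\label{criterion}
Under the assumptions of this section, let $\Phi\subset\Gamma$ be finite. For every finite simple group $S$ of sufficiently large rank there is a surjection $\rho:\Gamma\to S$ such that, with $m$ as above,
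\[
\nu(\rho\gamma)\le m/10\quad(\gamma\in\Phi\cap K),\qquad
\nu(\rho\gamma)\ge m/4\quad(\gamma\in\Phi\setminus K).
\]
\end{theorem}
\begin{proof}
Take $R$ and $b$ from Lemma~\ref{bend}, enlarge $R$ to contain $\pi(\Phi)$, and apply Lemma~\ref{sets}. Let $V$ be the space associated with $S$. For large $m$ we can write $m=zm_1+(z+1)m_2$ with $m_1,m_2$ as large as we wish. If $V$ is symplectic, or quadratic of even dimension, we take both $m_i$ even.

Choose spaces $V_i$ of dimension $m_i$, of the same kind as $V$ and over the same field. In the even-dimensional quadratic case, give $V_1$ the same sign as $V$. Put $V_\omega=V_i$ for $\omega\in\Omega_i$, and let $V_J$ be the sum of the $V_\omega$ over $\omega\in J$. Since $z$ is odd, $V_\Omega\cong V$, after rescaling the form in the odd-dimensional quadratic case.

Permuting the summands gives a homomorphism $\sigma:E\to\Cl(V)$, because $\Alt(\Omega_1)\times\Alt(\Omega_2)$ is perfect. Put $B=\Cl(V_I)$. It is quasisimple, and $|B/Z(B)|\ge b$ once the $m_i$ exceed a bound independent of the field. The groups $B_e=\Cl(V_{eI})$, $e\in R$, commute by Lemma~\ref{sets}(2). By Lemma~\ref{sets}(3) and repeated use of \eqref{gen}, the $\sigma(E)$-conjugates of $B$ generate $\Cl(V)$. Lemma~\ref{bend} now gives a surjection $\rho:\Gamma\to\Cl(V)$.

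Every element of $\prod_{e\in R}B_e$ has $\nu\le m/10$, which gives the first inequality. Let $e\in R\setminus\{1\}$. In the vector space cases, each cycle of $e$ on $\Omega_i$ contributes at most $m_i$ to the dimension of any eigenspace of $\sigma(e)$. So Lemma~\ref{sets}(1) gives $\nu(\sigma(e))\ge9m/20$, a bound that also holds for sets. For $\gamma\in\Phi\setminus K$ we conclude that $\nu(\rho\gamma)\ge9m/20-m/10>m/4$. Finally, compose $\rho$ with the projection to $S$.
\end{proof}

\section{Proofs of the main theorems}

For a lattice $\Lambda\ge\Gamma$, let $\Gamma_\Lambda$ denote the normal core of $\Gamma$ in $\Lambda$.

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Proposition~\ref{cryst} with $\Delta_0$ torsion-free. Choose a finite set $\mathcal T$ with $\Sigma\setminus\Gamma=\Gamma\mathcal T$. Let $\Phi$ consist of $v$, the elements $\lambda v\lambda^{-1}$ for $\lambda\in\mathcal T$, and representatives of the finitely many conjugacy classes of non-trivial torsion elements of $\Gamma$.

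Let $S$ have large rank, so that Theorem~\ref{criterion} applies and $|S|>[\Gamma:\Gamma_\Lambda]$ for every $\Lambda$. Let $\rho:\Gamma\to S$ be the resulting surjection, and put $\Theta=\ker\rho$. Non-trivial torsion elements lie outside $K$, so they have non-trivial image. Thus $\Theta$ is torsion-free.

We claim that for every lattice $\Lambda\ge\Gamma$,
\begin{equation}\label{claim}
\Xi\triangleleft\Lambda,\quad \Xi\le\Gamma,\quad \rho(\Xi)=S\quad\Longrightarrow\quad N_\Lambda(\Theta\cap\Xi)=\Gamma .
\end{equation}
Otherwise some $\lambda\in\mathcal T\cap\Lambda$ normalizes $\Theta\cap\Xi$. It induces $\alpha\in\Aut(S)$ with
\[
\rho(\lambda x\lambda^{-1})=\alpha(\rho(x))\qquad(x\in\Xi).
\]
Both sides are homomorphisms on $\Gamma_\Lambda$. They agree on a normal subgroup that maps onto the centerless group $S$, so they agree on $\Gamma_\Lambda$. By Proposition~\ref{cryst}(2), $v\in\Gamma_\Lambda$ and $\lambda v\lambda^{-1}\in K$, whereas $v\notin K$. Therefore
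\[
m/4\le\nu(\rho(v))=\nu(\rho(\lambda v\lambda^{-1}))\le m/10 .
\]
This contradiction proves \eqref{claim}.

Now let $\Delta$ be as in the theorem, possibly equal to $\Gamma$. Then $\Lambda=N_G(\Theta\cap\Delta)$ is a lattice containing $\Gamma$. Let $\Xi$ be the normal core of $\Delta$ in $\Lambda$. The group $\Gamma_\Lambda/\Xi$ is a subdirect product of copies of $\Gamma_\Lambda/(\Gamma_\Lambda\cap\Delta)$, which is a normal subgroup of $\Gamma/\Delta$. Hence $S$ is not a composition factor of $\Gamma/\Xi$, and so $\rho(\Xi)=S$. Since $\Lambda$ normalizes $\Theta\cap\Xi=(\Theta\cap\Delta)\cap\Xi$, we get $\Lambda=\Gamma$ from \eqref{claim}.
\end{proof}

For Theorem~\ref{covers} we also control the intermediate covers.

\begin{prop}\label{inter}
Let $S=\Alt(m)$ with $m$ large, and let $\Theta$ be as constructed above. If $\Theta\le\Gamma'\lneq\Gamma$, then $N_G(\Gamma')\le\Gamma$.
\end{prop}
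\begin{proof}
We first find a lattice $\Lambda$ containing both $\Gamma$ and $N_G(\Gamma')$. If $\Gamma$ is non-arithmetic, its commensurator is such a lattice \cite{Mar}.

If $\Gamma$ is arithmetic, the adjoint representation and restriction of scalars embed $\Comm(\Gamma)$ in some $\GL_h(\mathbb Q)$, in such a way that $\Lambda_0=\Comm(\Gamma)\cap\GL_h(\Z)$ is a lattice containing $\Gamma$ (see \cite{Bor}). For $m$ large in terms of $h$, the group $\Alt(m)$ is not a subquotient of any $\GL_h(\Z/k)$. Indeed, it would then be a subquotient of some $\GL_h(\mathbb F_p)$. For $\ell\ne p$, the $\ell$-subgroups of this group are monomial over $\overline{\mathbb F}_p$, so their derived length is bounded in terms of $h$. But the derived lengths of the Sylow $2$- and $3$-subgroups of $\Alt(m)$ tend to infinity.

It follows that $\Theta\,\Gamma(k)=\Gamma$ for every principal congruence subgroup $\Gamma(k)$. For $g\in N_G(\Gamma')$, the lattice $g\Lambda_0g^{-1}$ contains $\Gamma'\ge\Theta$ and some $\Gamma(k)$. Hence it contains $\Gamma$. The intersection of these lattices over all such $g$ is therefore a lattice containing $\Gamma$, and it is normalized by $N_G(\Gamma')$. Let $\Lambda$ be its normalizer.

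In both cases, $N_G(\Gamma')$ normalizes $\Gamma'\cap\Gamma_\Lambda$, and hence also the normal core of this group in $\Gamma_\Lambda$. That core is $\Theta\cap\Gamma_\Lambda$, because $\rho(\Gamma_\Lambda)=S$ is simple and $\rho(\Gamma')\ne S$. Now apply \eqref{claim} with $\Xi=\Gamma_\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{covers}]
We may assume that $\Gamma$ is torsion-free. Suppose that $B\lneq\Alt(m)$ satisfies $N_{\Alt(m)}(B)/B\cong T$, with $m$ large. By Proposition~\ref{inter}, the cover $\HH^n/\rho^{-1}(B)$ has isometry group $T$. Its degree is at least $m$. So it suffices to find such $B$ for infinitely many $m$. This realization problem is studied in \cite{ET}; we include a short construction.

By Frucht's theorem \cite{Fr}, there are simple graphs with arbitrarily large finite vertex sets $\mathcal V$ and automorphism group $T$. The Mathieu group $M_{11}$ has no outer automorphisms and acts primitively on a set $W$ of size $12$. Let $B=M_{11}^{\mathcal V}$ act with one orbit $W_x\cong W$ for each vertex $x$ and one orbit $W_x\times W_{x'}$ for each edge $\{x,x'\}$. Let $m$ be the total number of points.

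The point stabilizers are self-normalizing, and distinct orbits have distinct kernels. So $B$ has trivial centralizer in $\Sym(m)$, and its normalizer embeds in $\Aut(B)=B\rtimes\Sym(\mathcal V)$. The normalizer permutes the kernels of the orbits, so it is exactly $B\rtimes T$. This group consists of even permutations: $B$ is perfect, and interchanging two vertex orbits, interchanging two edge orbits, and reversing an edge take $12$, $144$ and $66$ transpositions respectively.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hyp}]
We first check that Proposition~\ref{cryst} holds for $\Gamma$, with $\Sigma=\Gamma$. Replace $\HH^n$ by a Cayley graph, geometrically finite subgroups by quasiconvex ones, and loxodromic elements by elements of infinite order. Let $C_H$ be the union of the geodesics with endpoints in $H$. An axis now means a geodesic joining the two fixed points at infinity, and axes with the same endpoints are identified.

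Then \eqref{gf} is quasiconvexity. The results cited for Lemma~\ref{adm} include the case without peripheral subgroups. The proofs of Lemmas~\ref{overlap}, \ref{dual} and~\ref{class} use only these facts and thin triangles.

In Lemma~\ref{axis} we choose the $a_i$ differently. The maximal finite subgroup normalized by $\Delta$ is normal in $\Gamma$, hence trivial. By Olshanskii \cite[\S3]{Ol}, there is then an element $a_1\in\Delta$ of infinite order whose axis has stabilizer $\langle a_1\rangle$ in $\Gamma$. By Minasyan \cite{Mi}, given finitely many quasiconvex subgroups of infinite index, $\Delta$ contains an element of infinite order with no non-trivial power conjugate into any of them. Choose $a_2$ in this way for $H_1,\dots,H_t,\langle a_1\rangle$, and $a_3$ for $\langle a_1\rangle,\langle a_2\rangle$.

The description of the axis of $w=a_1^sa_2^sa_3^s$ holds with $\epsilon$ replaced by a constant independent of $s$. Lemma~\ref{overlap}, applied along the segment $I_2$, gives part (2) of Lemma~\ref{axis} for large $s$. The same lemma bounds the overlaps of distinct translates of the $\alpha_i$. As before, an element preserving the axis of $w$ is a power of $w$ times an element preserving $\alpha_1$. It therefore lies in $\Delta$, which is part (1).

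The proof of Proposition~\ref{cryst} now applies unchanged. By residual finiteness, choose $\Delta_0$ containing no non-trivial element of $\Phi^{-1}\Phi$. Theorem~\ref{criterion}, applied to $\Phi^{-1}\Phi$, gives the result.
\end{proof}

\section{Remarks}\label{remarks}

The hypothesis on $S$ in Theorem~\ref{main} has the right form. Let $p\ge5$ be prime, and let $\Gamma$ be the group of the hyperbolic orbifold obtained from $S^3$ by putting cone angle $2\pi/p$ along the figure-eight knot. It is generated by elements of order $p$, so each of its non-trivial finite quotients has order divisible by $p$. This excludes $\Alt(m)$ for $5\le m<p$, so the bound on the rank cannot be uniform in $\Gamma$. It also excludes $\PSL(2,q)$ for the infinitely many primes $q\not\equiv0,\pm1\pmod p$, so large order is not enough.

For $n\le3$ the theorem covers every lattice. For $n\geq4$ we have not removed the hypothesis on $\Gamma$, although the proof needs only the two conclusions of Lemma~\ref{adm}.

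\begin{question}
Does Theorem~\ref{main} hold for every lattice in $\Isom(\HH^n)$?
\end{question}

By the proof of Proposition~\ref{inter}, large alternating quotients of an arithmetic lattice are not congruence quotients. A positive answer would therefore disprove the congruence subgroup property for the trialitarian lattices in dimension $7$. To our knowledge that problem is open.

Finally, our homomorphisms are very special: on any fixed finite subset of $\Gamma$ they are close to representations of a virtually abelian group. The results of Liebeck and Shalev \cite{LS1} on Fuchsian groups suggest asking about typical ones.

\begin{question}
Let $\Gamma$ be a lattice in $\PSL(2,\mathbb C)$. Does the proportion of surjections $\Gamma\to\Alt(m)$ whose kernel has normalizer $\Gamma$ tend to $1$ as $m\to\infty$?
\end{question}

\end{document}
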